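\documentclass[reqno,12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\K}{\mathbf K}
\newcommand{\cP}{\mathcal P}
\newcommand{\cL}{\mathcal L}
\newcommand{\p}{\mathfrak p}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fS}{\mathfrak S}
\newcommand{\Nm}{\mathrm N}
\newcommand{\eps}{\varepsilon}
\renewcommand{\d}{\,{\rm d}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\nr}{nr}
\DeclareMathOperator{\vol}{vol}
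\DeclareMathOperator{\Log}{Log}

\begin{document}
\title[Weyl's law for arithmetic three-manifolds]{The remainder in Weyl's law for arithmetic hyperbolic three-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that on every congruence arithmetic hyperbolic three-orbifold, compact or not, the oscillating part $S(t)$ of the spectral counting function has mean absolute value $\gg T/\log T$ on $[T,2T]$, and that $S(t)=\Omega_\pm(t/\log t)$. The power of $T$ is the one predicted by Poisson statistics. We also bound the number variance from below. These are three-dimensional counterparts of theorems of Selberg and of Luo and Sarnak on arithmetic surfaces. The proof evaluates an oscillating sum over closed geodesics of length $2\log T$, twice the length reached by a diagonal analysis of the trace formula. It combines Poisson summation over traces with the vertical Sato--Tate law for Kloosterman sums.
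\end{abstract}
\maketitle

\section{Introduction}

The eigenvalues of a generic negatively curved manifold are expected to be very evenly spaced, like those of a large random matrix. Arithmetic manifolds appear to be an exception. Computations of Bogomolny, Georgeot, Giannoni and Schmit~\cite{BGGS92} and of Bolte, Steil and Steiner~\cite{BSS92} indicate that their spectra behave locally like a Poisson process (see also~\cite{S95}). For surfaces there is rigorous evidence. On a general compact hyperbolic surface the known lower bounds for the remainder in Weyl's law are logarithmic~\cite{H76,R78}, but Selberg showed that for quaternion groups the remainder is $\Omega(t^{1/2}/\log t)$ (see~\cite{H76}). Up to the logarithm, this is the square root of the number of spectral parameters in $[t,t+1]$. Luo and Sarnak~\cite{LS94} proved a corresponding bound for the number variance. Both arguments rest on the high multiplicities in the length spectrum.

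Poisson statistics are also observed in dimension three, for instance in Steil's computations for Bianchi groups~\cite{St99}. Here $[t,t+1]$ contains about $t^2$ spectral parameters, so the remainder should have size $t^{1+o(1)}$. B\'erard's upper bound~\cite{B77} for closed manifolds is $O(t^2/\log t)$. Marklof~\cite{M96} studied the multiplicities of lengths on arithmetic three-orbifolds, with their effect on the eigenvalues in view. Jakobson, Polterovich and Toth~\cite{JPT08} gave a lower bound for the error in the one-term Weyl law in dimension at least three. Their bound comes from a smooth secondary term, and they point to the oscillating part as the natural object of study. As far as we know, a lower bound with the Poisson exponent has not been proved for any hyperbolic three-manifold.

Selberg's method does not give this exponent. An arithmetic Kleinian group has about $X^2$ traces of modulus at most $X$, and on average each has bounded weight in the trace formula. An average over $t\in[T,2T]$ separates the corresponding lengths only when $X^2$ is at most about $T$. This accounts for fluctuations of size about $T^{1/2}$. In this paper we obtain the Poisson exponent for all congruence groups by working with $X\asymp T$.

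We first fix notation. Let $k\subset\C$ be a number field with exactly one complex place, given by this inclusion, and let $O_k$ be its ring of integers. Let $A$ be a quaternion algebra over $k$ which is ramified at every real place, and let $\mathcal O$ be a maximal order. We regard $A^\times/k^\times$ as a subgroup of $\mathrm{PGL}_2(\C)$. A \emph{congruence lattice} is a subgroup $\Gamma\subset A^\times/k^\times$ which, for some non-zero ideal $\mathfrak n$, contains the image of
$$\{\gamma\in\mathcal O:\ \nr\gamma=1,\ \gamma\equiv1\ (\mathrm{mod}\ \mathfrak n)\}$$
with finite index. Denote the eigenvalues of the Laplacian on $\Gamma\backslash\mathbb H^3$ by $1+t_j^2$, and put
$$N(t):=\#\{j:0<t_j\leq t\}-\frac1{4\pi}\int_{-t}^t\frac{\varphi'}{\varphi}(1+iu)\d u.$$
Here $\varphi$ is the scattering determinant, and the integral is omitted if $\Gamma$ is cocompact. We write $N=N_0+S$, where
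$$N_0(t)=\frac{\vol(\Gamma\backslash\mathbb H^3)}{6\pi^2}t^3+b_1t\log t+b_2t+O(1)$$
is the smooth part supplied by the trace formula (see Lemma~\ref{lem:trace}). For a closed manifold, $N_0(t)$ is exactly the first term.

\begin{theorem}\label{th:weyl}
Let $\Gamma$ be a congruence lattice. For all large enough $T$,
\begin{equation}\label{eq:L1}
\frac1T\int_T^{2T}|S(t)|\d t\gg_\Gamma\frac T{\log T}.
\end{equation}
Moreover, $S(t)=\Omega_\pm(t/\log t)$.
\end{theorem}

Our second result concerns the number variance
$$V(T,\Delta):=\frac1T\int_T^{2T}\big(S(t+\tfrac\Delta2)-S(t-\tfrac\Delta2)\big)^2\d t.$$

\begin{theorem}\label{th:variance}
Let $\Gamma$ be a congruence lattice. For all large enough $T$, uniformly for $0<\Delta\leq1/\log T$, we have $V(T,\Delta)\gg_\Gamma\Delta^2T^2$.
\end{theorem}

\begin{remark}
\begin{enumerate}
\item A window of length $\Delta$ contains on average $L\asymp\Delta T^2$ spectral parameters. Random matrix statistics would give a variance of order $\log L$, and Poisson statistics a variance of order $L$. Theorem~\ref{th:variance} gives $\gg L^2/T^2$. This excludes the former for $T^{1+\eps}\leq L\ll T^2/\log T$, and is $\gg L/\log T$ at the top of this range.
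\item The Poisson model suggests that the true order of the left hand side of~\eqref{eq:L1} is $T/\sqrt{\log T}$. We do not obtain this power of the logarithm, and we prove no new upper bound. The congruence hypothesis is essential to the argument.
\end{enumerate}
\end{remark}

For Bianchi groups the continuous spectrum can be left out.

\begin{cor}\label{cor:bianchi}
Let $k$ be imaginary quadratic and $\Gamma=\mathrm{PSL}_2(O_k)$. There are constants $b_1',b_2'$ such that
$$\#\{j:0<t_j\leq t\}=\frac{\vol(\Gamma\backslash\mathbb H^3)}{6\pi^2}t^3+b_1't\log t+b_2't+\Omega_\pm\Big(\frac t{\log t}\Big).$$
\end{cor}

These statements follow from an asymptotic formula for closed geodesics. A loxodromic (possibly hyperbolic) element $\gamma\in\Gamma$ is conjugate in $\mathrm{PGL}_2(\C)$ to $\mathrm{diag}(\lambda,\lambda^{-1})$ with $|\lambda|>1$, and has length $\ell_\gamma=2\log|\lambda|$. Its weight in the trace formula is
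$$\Lambda(\gamma):=\frac{\ell_{\gamma_0}}{m_\gamma|\lambda-\lambda^{-1}|^2}.$$
Here $\gamma_0$ is a loxodromic element of least length in the centralizer of $\gamma$ in $\Gamma$, and $m_\gamma$ is the order of the torsion subgroup of this centralizer. Sums over $\{\gamma\}$ run over the loxodromic conjugacy classes of $\Gamma$, and $e(x):=\exp(2\pi ix)$.

\begin{theorem}\label{th:geodesics}
Let $\Gamma$ be a congruence lattice. For each $c>0$ there is a real number $\fS_\Gamma(c)$ such that, for every $W\in C_c^\infty(0,\infty)$ and as $X\to\infty$,
$$\sum_{\{\gamma\}}\Lambda(\gamma)W\Big(\frac{e^{\ell_\gamma/2}}X\Big)e\big(2c\,e^{\ell_\gamma/2}\big)=\Big(e(\tfrac18)\fS_\Gamma(c)\int_0^\infty W(u)u^{\frac12}\d u+o(1)\Big)X^{\frac32}.$$
Moreover, $\fS_\Gamma(c)>0$ for some $c>0$.
\end{theorem}

The main term has the same origin as the oscillations in Gauss's circle problem~\cite{Ha15}. The traces form a lattice-like subset of $\C$, and the length is nearly a radial function of the trace. The difficulty is that each trace is weighted by a class number. After Poisson summation, Weil's bound for Kloosterman sums only gives an error term $O(X^{3/2+\eps})$. We gain a small power of $\log X$ by a method of Hooley~\cite{Ho64}, combined as in Fouvry and Michel~\cite{FM03} with Katz's vertical Sato--Tate law~\cite{K88}.

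Several other ingredients have earlier sources. Zagier's $L$-function~\cite{Z77} was applied to closed geodesics by Soundararajan and Young~\cite{SY13}, following Kuznetsov and Bykovskii. Altu\u g~\cite{A15} combined its approximate functional equation with Poisson summation in the trace formula; see~\cite{EEKW24,C25} for extensions. Expansions of length multiplicities in additive characters appear for the modular group in~\cite{BLS96,P02}. For the same group, Li and Sarnak~\cite{LiS} went beyond the diagonal range with the Kuznetsov formula.

Implied constants may depend on $\Gamma$, $c$, $W$ and $\eps$. We write $s=\sigma+i\Im s$. The symbol $|\cdot|$ is the usual modulus on $\C$, and $|\cdot|_v$ is the normalized absolute value at a real or finite place $v$.

\section{Selberg trace formula}

This section relates $S(t)$ to closed geodesics and groups the geodesics by trace. Put $\widetilde g(t):=\int_\R g(u)e^{-itu}\d u$.

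\begin{lemma}\label{lem:trace}
There is a continuous function $m$ on $[0,\infty)$, with
$$m(t)=\frac{\vol(\Gamma\backslash\mathbb H^3)}{2\pi^2}t^2+b\log t+b'+O(t^{-2})\qquad(t\geq1)$$
for some constants $b,b'$, such that the following holds for $N_0(t):=\int_0^tm$ and $S:=N-N_0$. If $g$ is even, and is either smooth and compactly supported or a Gaussian, then
\begin{equation}\label{eq:trace}
\int_0^\infty\widetilde g(t)\d S(t)=\sum_{\{\gamma\}}\Lambda(\gamma)g(\ell_\gamma)+O\Big(\max_{0\leq y\leq1}|\widetilde g(iy)|\Big).
\end{equation}
The total variation of $S$ on $[0,t]$ is $O(1+t^3)$.
\end{lemma}

\begin{proof}
We use the trace formula for cofinite Kleinian groups (\cite[Chapters 5 and 6]{EGM98}, and~\cite{F05} for any number of cusps). It expresses
$$\sum_j\widetilde g(t_j)-\frac1{4\pi}\int_\R\widetilde g(t)\frac{\varphi'}\varphi(1+it)\d t-\frac{\vol(\Gamma\backslash\mathbb H^3)}{4\pi^2}\int_\R\widetilde g(t)t^2\d t-\sum_{\{\gamma\}}\Lambda(\gamma)g(\ell_\gamma)$$
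as a fixed finite linear combination of
$$g(0),\qquad\widetilde g(0),\qquad\int_\R\widetilde g(t)\frac{\Gamma'}{\Gamma}(1+it)\d t,\qquad\int_0^\infty\frac{g(u)\sinh u}{\cosh u-1+d}\d u\quad(d>0).$$
The last kernel differs from $1$ by a smooth function which decays exponentially with its derivatives. By Fourier inversion and Stirling's formula, each of these terms is therefore a multiple of $\widetilde g(0)$ plus the integral of $\widetilde g$ over $(0,\infty)$ against a function of the form $b\log t+b'+O(t^{-2})$. This defines $m$. The multiples of $\widetilde g(0)$ and the eigenvalues in $[0,1]$ give the error term. The last assertion is the standard bound $\#\{j:|t_j|\leq t\}+\int_0^t|\varphi'/\varphi(1+iu)|\d u\ll1+t^3$; see~\cite[Chapter 6]{EGM98}.
\end{proof}

Let $G$ be the algebraic group of elements of $A$ of reduced norm $1$, and let $\Gamma^1$ be the inverse image of $\Gamma$ in $G(k)$. By strong approximation and the congruence hypothesis,
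$$\Gamma^1=G(k)\cap\K,\qquad G(\A)=G(k)G(\C)\K.$$
Here $\A$ is the adele ring of $k$, and $\K$ is the product of the compact groups $G(k_v)$ at the real places with a compact open subgroup at the finite places.

The image of $\Gamma^1$ is the kernel of $\nr:\Gamma\to k^\times/k^{\times2}$. Choose representatives $\gamma_n\in A^\times$ of its cosets, indexed by their reduced norms $n$, with $\gamma_1=1$. The norms form a finite set $\mathcal N$. After scaling the $\gamma_n$, we may assume that $n$ and all traces on $\gamma_n\Gamma^1$ lie in $O_k$. Each set $\gamma_n\Gamma^1$ is stable under conjugation by $\Gamma^1$.

For an element of $\gamma_n\Gamma^1$ of trace $\tau$, put $\delta:=\tau^2-4n$. Then $|\lambda-\lambda^{-1}|^2=|\delta/n|$. If $|\tau|$ is large, the element is loxodromic and its length $\ell_n(\tau)$ satisfies
\begin{equation}\label{eq:length}
e^{\ell_n(\tau)/2}=|n|^{-\frac12}|\tau|+O(|\tau|^{-1}).
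\end{equation}
The number $\ell_{\gamma_0}/m_\gamma$ is the covolume of the centralizer of $\gamma$ in $\Gamma$ inside its centralizer in $\mathrm{PGL}_2(\C)$. When a class is split into classes under a subgroup of finite index, the sum of these covolumes is multiplied by the index. Hence, if $g$ is supported on large lengths,
\begin{equation}\label{eq:bytrace}
\sum_{\{\gamma\}}\Lambda(\gamma)g(\ell_\gamma)=\sum_{n\in\mathcal N}\sum_{\tau\in O_k}\alpha_n(\tau)g(\ell_n(\tau)),\qquad\alpha_n(\tau):=\frac{C_n'}{|\delta|}\sum_\gamma\vol\big(\Gamma^1_\gamma\backslash G_\gamma(\C)\big).
\end{equation}
Here $C_n'>0$ is a constant, subscripts denote centralizers, and $\gamma$ runs over the $\Gamma^1$-classes of trace $\tau$ in $\gamma_n\Gamma^1$.

\section{Class numbers and local densities}\label{sec:local}

Our aim here is to write $\alpha_n(\tau)$ in a form suited to Poisson summation. We fix $n\in\mathcal N$ until the end of Section~\ref{sec:twisted}.

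Choose a finite set $\cP$ of prime ideals, containing those which divide $2n$ or the discriminant $D_k$, with the following properties. For $\p\notin\cP$ the algebra $A$ splits at $\p$ and $\gamma_n\in\mathrm{GL}_2(O_\p)$, and
$$\K=\K_\Sigma\times\prod_{\p\notin\cP}\mathrm{SL}_2(O_\p),$$
where $\Sigma$ consists of $\cP$ and the real places. Put $k_\Sigma:=\prod_{v\in\Sigma}k_v$. Let $\psi=\prod_v\psi_v$ be the standard character of $\A/k$, with complex component $z\mapsto e(z+\overline z)$. We use self-dual measures and write $\widehat f(\xi)=\int f(x)\psi(-x\xi)\d x$.

The trace pushes the invariant probability measure on $\gamma_n\K_\Sigma$ forward to a measure on $k_\Sigma$. We denote its density by $\Theta$, and define $\theta_\p$ in the same way for $\p\notin\cP$. The trace is a submersion away from the scalars, so these densities are continuous wherever no component of $\delta$ vanishes.

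We begin with the primes $\p\notin\cP$. Write $q:=\Nm\p$ and $z:=q^{-s}$. For $\tau\in O_\p$, let $\rho_j(\tau)$ be the number of roots of $x^2-\tau x+n$ modulo $\p^j$, with $\rho_0=1$, and put
$$\cL_\p(s,\tau):=\frac1{1+z}\sum_{j\geq0}\rho_j(\tau)z^j,\qquad r_\p:=\rho_1-1+\frac1q,\qquad r_{\p^j}:=\rho_j-\rho_{j-1}\quad(j\geq2).$$
We extend these functions of $\tau$ by zero outside $O_\p$. From the definitions,
\begin{equation}\label{eq:localexp}
\cL_\p(s,\tau)=\frac1{1-z^2}\Big(1-\frac zq+\sum_{j\geq1}r_{\p^j}(\tau)z^j\Big).
\end{equation}
We also need the Kloosterman integrals
$$I_\p(\xi):=\int_{O_\p^\times}\psi_\p\big(-\xi(x+n/x)\big)\d x.$$
The bounds of Weil and Sali\'e state that
\begin{equation}\label{eq:weil}
|I_\p(\xi)|\leq2|\xi|_\p^{-\frac12}\qquad(|\xi|_\p>1).
\end{equation}
Finally, $\chi$ denotes the quadratic character, local or global, attached to $\sqrt\delta$.

\begin{lemma}\label{lem:local}
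Let $\p\notin\cP$ and $\tau\in O_\p$ with $\delta\neq0$, and put $f_\p:=\lfloor\frac12\mathrm{ord}_\p\delta\rfloor$.
\begin{enumerate}
\item We have $\theta_\p(\tau)=\cL_\p(1,\tau)$.
\item We have $\cL_\p(s,\tau)=L_\p(s,\chi)P_\p(s)$, where $q^{f_\p s}P_\p(s)$ is entire and invariant under $s\mapsto1-s$, and $|P_\p(s)|\leq2f_\p+1$ for $\sigma\geq\frac12$.
\item For $j\geq1$ we have $|r_{\p^j}|\leq2q^{j/2}$. Moreover $\widehat r_{\p^j}(\xi)=I_\p(\xi)$ if $|\xi|_\p=q^j$, and $\widehat r_{\p^j}(\xi)=0$ otherwise.
\end{enumerate}
\end{lemma}

\begin{proof}
Matrices modulo $\p^m$ of trace $\tau$ and determinant $n$ correspond to solutions of $yy'\equiv x^2-\tau x+n$. Sorting by the valuation of $y$, we find that their number is
$$q^{2m}(1-q^{-1})\sum_{j<m}\rho_jq^{-j}+\rho_mq^m.$$
Dividing by $q^{2m}(1-q^{-2})$ and letting $m\to\infty$ gives (1).

Since $q$ is odd, $\rho_j$ is the number of square roots of $\delta$ modulo $\p^j$. It equals $q^{\lfloor j/2\rfloor}$ for $j\leq\mathrm{ord}_\p\delta$. For larger $j$ it equals $2q^{f_\p}$ if $\delta$ is a square, and $0$ otherwise. Summing the series gives
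$$P_\p(s)=\sum_{0\leq i\leq f_\p}(qz^2)^i-\chi(\p)z\sum_{0\leq i<f_\p}(qz^2)^i.$$
This implies (2), and the values of $\rho_j$ give the bound in (3).

For $j\geq1$, the function $\rho_j$ is the sum, over the invertible classes $x$ modulo $\p^j$, of the indicator functions of $x+n/x+\p^j$. Thus $\widehat\rho_j$ is the restriction of $I_\p$ to $|\xi|_\p\leq q^j$. Since $I_\p=1-1/q$ on $O_\p$, the rest of (3) follows.
\end{proof}

Next we treat the places in $\Sigma$. For $\tau\in k_\Sigma$, let $\mathfrak d_\p$ be the conductor of $\chi$ at $\p\in\cP$, and put
$$Q_0(\tau):=|D_k|\prod_{\p\in\cP}\Nm\mathfrak d_\p\prod_{v\in\Sigma}|\delta|_v,\qquad\Theta_s(\tau):=\Theta(\tau)Q_0(\tau)^{\frac{s-1}2}\prod_{\p\in\cP}\frac{L_\p(s,\chi)}{L_\p(1,\chi)}.$$
When $\sigma>1$ we set $\Theta_s(\tau)=0$ if a component of $\delta$ vanishes. Tile $k_\Sigma$ by translates $y+\mathcal B$ of the box $\mathcal B:=\prod_{v\text{ real}}[0,1)\times\prod_{\p\in\cP}O_\p$, and define
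$$\|f\|_*:=\sum_y\sup_{y+\mathcal B}|\widehat f\,|.$$

\begin{lemma}\label{lem:theta}
We have
\begin{equation}\label{eq:thetahat}
\widehat\Theta(\xi)\ll\prod_{v\in\Sigma}(1+|\xi|_v)^{-\frac32}.
\end{equation}
In particular $\Theta$ is continuous and $\|\Theta\|_*<\infty$. For fixed $\sigma\in(1,2]$, the function $\Theta_s$ is continuous and $\|\Theta_s\|_*\ll_\sigma|s|^{O(1)}$.
\end{lemma}

\begin{proof}
At a real place, the factor of $\Theta_s$ is a constant multiple of $(4n_v-x^2)_+^{s/2}$. For $1\leq\sigma\leq2$ its Fourier transform is $\ll|s|^2(1+|\xi|)^{-3/2}$. To see this, cut off smoothly at distance $1/|\xi|$ from the endpoints and integrate the remaining part twice by parts.

The part of $\gamma_n\K_\Sigma$ over $\cP$ is a finite disjoint union of products of compact open sets. So the corresponding factor of $\widehat\Theta$ is a finite sum of products of integrals of $\psi_\p(-\xi\tr x)$ over compact open subsets of the three-dimensional manifold $\nr x=n$. The only critical points of the trace on this manifold are the scalars. The Hessian there is a non-zero multiple of the norm form on pure quaternions, which is non-degenerate. By $\p$-adic stationary phase each integral is $\ll(1+|\xi|_\p)^{-3/2}$. This proves~\eqref{eq:thetahat}.

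The factor of $\Theta_s/\Theta$ at $\p\in\cP$ depends only on $j=\mathrm{ord}_\p\delta$ and on the square class of $\delta$, and is $O(\Nm\p^{-j(\sigma-1)/2})$. Since $x^2-4n$ has simple roots, each level set of these two invariants in $O_\p$ is a disjoint union of $O(1)$ balls. The Fourier transform of the indicator function of a ball has $L^1$ norm $1$. Hence the Fourier transform of this factor, restricted to $O_\p$, has $L^1$ norm $O_\sigma(1)$. The $L^1$ norm of the Fourier transform is submultiplicative, and $\widehat\Theta_s$ is invariant under $\prod_{\p\in\cP}O_\p$. The bound for $\|\Theta_s\|_*$ follows.
\end{proof}

We call $\tau\in O_k$ \emph{admissible} if $|\tau|\asymp X$ and $\Theta(\tau)\neq0$, where $X$ is large. If $|\tau|\asymp X$ and $\tau$ is not admissible, then $\alpha_n(\tau)=0$. An admissible $\tau$ is \emph{exceptional} if $k(\sqrt\delta)/k$ is unramified at every prime outside $\cP$. We put $Q(\tau):=|\delta|^2Q_0(\tau)$.

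\begin{lemma}\label{lem:admissible}
If $\tau$ is admissible, then $\delta$ is negative at every real place and is not a square in $k$. There are $O(X^2)$ admissible and $O(X^\eps)$ exceptional $\tau$. Moreover,
\begin{equation}\label{eq:conductors}
\sum_{\tau\ \mathrm{admissible}}Q(\tau)^{-\frac16}\ll X^{\frac43+\eps}.
\end{equation}
\end{lemma}

\begin{proof}
The sign of $\delta$ is forced by the support of $\Theta$. Every element of $\Gamma$ has a power represented by an element of $\mathcal O$ of norm $1$. Hence $\tr^2/\nr$ is integral on $\gamma_n\Gamma^1$, and by continuity on $\gamma_n\K$. Thus $\tau^2/n\in O_k$. The ratio $u$ of the roots of $x^2-\tau x+n$ satisfies $u+u^{-1}=\tau^2/n-2$. So $u$ is a unit of $k(\sqrt\delta)$, it is not a root of unity, and its conjugates are $O(X^2)$.

If $\delta$ were a square, then $k$ would have no real place and would contain $u$. This is impossible in an imaginary quadratic field. For exceptional $\tau$ there are finitely many possible fields $k(\sqrt\delta)$, and each contains $(\log X)^{O(1)}$ such units.

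By the product formula, $Q(\tau)\asymp X^4\prod_{v\in\Sigma}|\delta|_v\gg1$, and each $|\delta|_v$ is bounded. Split the admissible $\tau$ into $(\log X)^{O(1)}$ classes in which $|\delta|_v\asymp y_v$ for $v\in\Sigma$, and put $y:=\prod_vy_v$. A class is covered by $O(1)$ products of balls of radii $O(y_v)$ in $k_\Sigma$. Distinct integers $\tau,\tau'$ in such a product satisfy $|\tau-\tau'|^2y\gg1$. So the class has $O(1+X^2y)$ elements, and contributes $O(X^{4/3})$ to~\eqref{eq:conductors}. The same spacing argument with $y_v=1$ bounds the total number of admissible $\tau$.
\end{proof}

For admissible $\tau$, let $\cL(s,\tau):=\prod_{\p\notin\cP}\cL_\p(s,\tau)$. By Lemmas~\ref{lem:local} and~\ref{lem:admissible}, this extends to an entire function. The next statement is a case of Siegel's mass formula (compare~\cite{BR95}). We include the derivation.

\begin{proposition}\label{prop:mass}
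There is a constant $C_n>0$ such that $\alpha_n(\tau)=C_n\Theta(\tau)\cL(1,\tau)$ for every admissible $\tau$ which is not exceptional. For exceptional $\tau$ we have $0\leq\alpha_n(\tau)\leq2C_n\Theta(\tau)\cL(1,\tau)$.
\end{proposition}

\begin{proof}
Let $K:=k(\sqrt\delta)$, and let $Y$ be the variety of elements of $A$ of trace $\tau$ and norm $n$. We use standard facts on quaternion algebras from~\cite{V80}. Since $Y$ has points everywhere locally, $K$ embeds in $A$, and there is a point $y_0\in Y(k)$.

By the Skolem--Noether theorem, each point of $Y(k)$ is $x^{-1}y_0x$ with $x\in A^\times$. The class of $\nr x$ identifies the $G(k)$-orbits with $\nr(A^\times)/\Nm_{K/k}K^\times$, and the same holds locally. Define $\kappa:Y(\A)\to\{\pm1\}$ by $\kappa(x^{-1}y_0x):=\chi(\nr x)$. The group $\nr(A^\times)$ consists of the elements of $k^\times$ which are positive at all real places. Therefore, by Hasse's norm theorem and Artin reciprocity, the $G(k)$-orbits on $Y(k)$ correspond bijectively to the $G(\A)$-orbits on which $\kappa=1$.

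Let $f\in C_c(Y(\C))$ be non-negative and non-zero, let $\mathcal I(f)$ be its integral over $G_{y_0}(\C)\backslash G(\C)$, and put $\Phi:=f\otimes1_{\gamma_n\K}$. We unfold
$$J:=\int_{G(k)\backslash G(\A)}\sum_{y\in Y(k)}\Phi(x^{-1}yx)\d x$$
in two ways. Below, $\doteq$ denotes equality up to a positive factor independent of $\tau$ and $f$. Strong approximation and~\eqref{eq:bytrace} give $J\doteq|\delta|\alpha_n(\tau)\mathcal I(f)$.

On the other hand, each stabilizer is the norm one torus of $K/k$, which has Tamagawa number $2$ (see~\cite{O63}). With the convergence factors $L_\p(1,\chi)$, its adelic quotient thus has volume $\doteq2L(1,\chi)$. By the product formula, the quotient measure on the orbits may be computed from any invariant volume form on $Y$ defined over $k$. We take the Leray form $\varpi$ of the trace with respect to a fixed invariant form on $\nr x=n$. This gives
$$J\doteq L(1,\chi)\int_{Y(\A)}(1+\kappa)\Phi\d\mu,\qquad\mu:=\prod_{v\mid\infty}|\varpi|_v\prod_\p L_\p(1,\chi)^{-1}|\varpi|_\p.$$

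The trace-free parts of the points of $Y(\C)$ form a quadric in $\C^3$ which scales by $\sqrt\delta$, and so does $\varpi$. Hence the integral of $f$ against $|\varpi|_\C$ is $\doteq|\delta|\mathcal I(f)$. The other local integrals of $\Phi$ are $\Theta(\tau)$ and the $\theta_\p(\tau)$, multiplied by the volumes of the corresponding factors of $\K$. By Lemma~\ref{lem:local}(1),
$$L(1,\chi)\int_{Y(\A)}\Phi\d\mu\doteq|\delta|\mathcal I(f)\Theta(\tau)\cL(1,\tau).$$
The integral of $\kappa\Phi$ is at most that of $\Phi$ in modulus. If $K/k$ ramifies at some $\p\notin\cP$, there is an $x\in\mathrm{GL}_2(O_\p)$ with $\chi_\p(\det x)=-1$. Conjugation by $x$ preserves $\Phi$ and $\mu$ and changes the sign of $\kappa$. So in this case the integral of $\kappa\Phi$ vanishes.
\end{proof}

From now on $\fa,\fb,\fc$ denote integral ideals with no prime factor in $\cP$, and $\omega(\fb)$ is the number of prime factors of $\fb$. Put $r_\fb:=\prod_{\p^j\|\fb}r_{\p^j}$. By~\eqref{eq:localexp}, for $\sigma>1$ we have the absolutely convergent expansion
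\begin{equation}\label{eq:expansion}
\cL(s,\tau)=\sum_\fb\frac{Z_\fb(s)r_\fb(\tau)}{\Nm\fb^s},\qquad Z_\fb(s):=\prod_{\p\notin\cP}(1-\Nm\p^{-2s})^{-1}\prod_{\p\notin\cP,\ \p\nmid\fb}(1-\Nm\p^{-1-s}).
\end{equation}
The functions $Z_\fb$ are holomorphic and uniformly bounded for $\sigma\geq\frac23$.

\begin{lemma}\label{lem:afe}
There is a function $H$, independent of $\tau$, with the following properties. It is holomorphic in $\frac23\leq\sigma\leq2$ apart from a simple pole of residue $1$ at $s=1$, and it decays exponentially in this strip. For admissible $\tau$,
\begin{equation}\label{eq:afe}
\Theta(\tau)\cL(1,\tau)=\sum_\fb\frac{r_\fb(\tau)}{2\pi i}\int_{(2)}H(s)Z_\fb(s)\frac{|\tau|^{2s-2}}{\Nm\fb^s}\Theta_s(\tau)\d s+O(X^{-2+\eps}).
\end{equation}
Moreover $\Theta(\tau)\cL(1,\tau)\ll X^\eps$, and so $\alpha_n(\tau)\ll X^\eps$.
\end{lemma}

\begin{proof}
Since $\delta$ is negative at the real places, the gamma factor $L_\infty(s)$ of $\chi$ is independent of $\tau$. By the product formula, $Q(\tau)$ is the product of $|D_k|$, the norm of the conductor of $\chi$, and $\prod_{\p\notin\cP}\Nm\p^{2f_\p}$. Hecke's functional equation and Lemma~\ref{lem:local}(2) show that
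$$\cL^*(s):=Q(\tau)^{\frac s2}L_\infty(s)\cL(s,\tau)\prod_{\p\in\cP}L_\p(s,\chi)$$
is entire and invariant under $s\mapsto1-s$. Shifting the contour gives
$$\cL^*(1)=\frac1{2\pi i}\int_{(\sigma)}\cL^*(s)\Big(\frac1{s-1}+\frac1s\Big)\d s\qquad(\sigma>1).$$
With $H(s):=\frac{L_\infty(s)}{L_\infty(1)}\big(\frac1{s-1}+\frac1s\big)$, this reads
$$\Theta(\tau)\cL(1,\tau)=\frac1{2\pi i}\int_{(\sigma)}H(s)|\delta|^{s-1}\Theta_s(\tau)\cL(s,\tau)\d s.$$
On the line $\sigma=1+\eps$ we have $\Theta_s(\tau)\ll1$, and $\cL(s,\tau)\ll X^\eps$ by Lemma~\ref{lem:local}(2) and the divisor bound. This gives the upper bound. Since $|\delta|^{s-1}=|\tau|^{2s-2}(1+O(|s|X^{-2}))$, we may also replace $|\delta|$ by $|\tau|^2$ with the stated error. We then move to $\sigma=2$ and insert~\eqref{eq:expansion}.
\end{proof}

\section{Kloosterman sums in thin annuli}

The frequencies produced by Poisson summation will lie close to the circle $|\xi|=c$. In this section we bound the total size of the Kloosterman integrals attached to them. The first step is a version of the classical estimate with exponent $\frac13$ in the circle problem.

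\begin{lemma}\label{lem:annulus}
Let $\eta\geq0$. In any coset of $\fc^{-1}$ in $k$, the number of $\xi$ with $\big||\xi|-c\big|\leq\eta$ whose real conjugates lie in a given unit cube is
$$\ll\eta(1+\eta)\Nm\fc+\Nm\fc^{\frac13}.$$
\end{lemma}

\begin{proof}
Two distinct such points satisfy $|\xi-\xi'|^2\geq|\Nm(\xi-\xi')|\geq1/\Nm\fc$. This settles the case $\eta\geq1$. By monotonicity we may then assume that $\Nm\fc^{-2/3}\leq\eta\leq1$.

Let $\phi$ be a non-negative Schwartz function on $\C$, with compactly supported Fourier transform, which is at least $1$ on the disc of radius $2$. The function
$$\xi\mapsto\frac1\eta\int_0^{2\pi}\phi\Big(\frac{\xi-ce^{i\vartheta}}\eta\Big)\d\vartheta$$
is $\gg1$ on the annulus. By the decay of the Bessel function $J_0$, its Fourier transform at $\tau$ is $\ll\eta(1+|\tau|)^{-1/2}$, and it is supported in $|\tau|\ll1/\eta$. We majorize the cube by a translate of a fixed non-negative Schwartz function with compactly supported Fourier transform.

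Poisson summation over $\fc^{-1}$ now bounds the number of points by
$$\ll\eta\Nm\fc\Big(1+\sum_{0<|\tau|\ll1/\eta}|\tau|^{-\frac12}\Big),$$
where $\tau$ runs over the elements of the dual lattice with bounded real conjugates. The dual lattice is $\fc$ times the inverse different. So these elements, together with $0$, are $\gg\Nm\fc^{1/2}$ apart in $\C$, and $O(R^2/\Nm\fc)$ of them satisfy $0<|\tau|\leq R$. The sum is therefore $O(\eta^{-3/2}/\Nm\fc)$. The lemma follows, since $\eta^{-1/2}\leq\Nm\fc^{1/3}$.
\end{proof}

For $\xi\in k$, let $\fb(\xi)$ be the part prime to $\cP$ of the denominator of $\xi$, and put $I(\xi):=\prod_{\p\mid\fb(\xi)}I_\p(\xi)$. Define a multiplicative function by
$$\nu(\p^j):=\Nm\p^{-\frac j2}\sum_{\xi\in k_\p/O_\p,\ |\xi|_\p=\Nm\p^j}|I_\p(\xi)|.$$
By~\eqref{eq:weil} we have $\nu(\p^j)\leq2$.

We use two known results. The first is the vertical Sato--Tate law. As the prime $p$ tends to infinity, the numbers $p^{-1/2}\sum_{x\in\mathbb F_p^\times}e((x+b/x)/p)$ become equidistributed for the measure $\frac1{2\pi}\sqrt{4-x^2}\d x$. This holds when $b$ runs over $\mathbb F_p^\times$ (Katz~\cite{K88}) and when $b$ runs over the non-zero squares (see~\cite{Mi95,FM03}). Hence it also holds when $b$ runs over the non-squares. If $\Nm\p=p$, then $\nu(\p)$ is $1-1/p$ times the mean modulus of these numbers over the square class of $n$. Thus $\nu(\p)$ tends to $8/(3\pi)$, and
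\begin{equation}\label{eq:katz}
\nu(\p)\leq0.85\quad\text{for all but finitely many }\p\text{ of degree one}.
\end{equation}

The second is a standard mean value bound. If $f\geq0$ is multiplicative on ideals, with $f(\p)\leq6$ and $f(\p^j)\leq2\Nm\p^{j/4}$, then
\begin{equation}\label{eq:HT}
\sum_{\Nm\fb\leq x}f(\fb)\ll\frac x{\log x}\exp\Big(\sum_{\Nm\p\leq x}\frac{f(\p)}{\Nm\p}\Big)\qquad(x\geq2),
\end{equation}
uniformly in $f$. This is~\cite[Theorem 01]{HT88}, applied to $m\mapsto\sum_{\Nm\fb=m}f(\fb)$.

\begin{proposition}\label{prop:annulus}
Let $B\geq1$, $\eta\geq0$ and $y\in k_\Sigma$. The sum of $|I(\xi)|$ over the $\xi\in k$ with
$$B\leq\Nm\fb(\xi)<2B,\qquad\big||\xi|-c\big|\leq\eta,\qquad\xi\in y+\mathcal B$$
is $\ll\eta(1+\eta)B^{3/2}(\log2B)^{-1/7}+B^{9/10}$, uniformly in $y$.
\end{proposition}

\begin{proof}
Fix $\fb=\fb(\xi)$, and write $\fb=\fa\fc$ with $\fa,\fc$ coprime and $\Nm\fa\leq B^{1/20}$. Sort the $\xi$ by their classes modulo $O_\p$ for $\p\mid\fa$. Each class lies in one coset of $\fc^{-1}$, and $\prod_{\p\mid\fa}I_\p$ is constant on it. We apply~\eqref{eq:weil} at the primes dividing $\fc$, and then Lemma~\ref{lem:annulus}. The contribution of $\fb$ is
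$$\ll\nu(\fa)2^{\omega(\fc)}\Big(\frac{\Nm\fa}{\Nm\fc}\Big)^{\frac12}\big(\eta(1+\eta)\Nm\fc+\Nm\fc^{\frac13}\big)\ll\nu(\fa)2^{\omega(\fc)}\big(\eta(1+\eta)B^{\frac12}+B^{-\frac2{15}}\big).$$
It therefore suffices to choose the factorizations so that
\begin{equation}\label{eq:hooley}
\sum_{\Nm\fb<2B}\nu(\fa)2^{\omega(\fc)}\ll B(\log2B)^{-\frac17}.
\end{equation}

We may assume that $B$ is large. Define $R$ by $\log R=\log B/(100\log\log B)$, and let $\fb_R$ be the largest divisor of $\fb$ composed of primes of norm at most $R$.

If $\Nm\fb_R\leq B^{1/20}$, we take $\fa=\fb_R$. By~\eqref{eq:katz} and~\eqref{eq:HT}, these $\fb$ contribute to~\eqref{eq:hooley}
$$\ll\frac B{\log B}(\log R)^{0.85}\Big(\frac{\log B}{\log R}\Big)^2\ll\frac{B(\log\log B)^2}{(\log B)^{0.15}},$$
which is acceptable because $0.15>\frac17$. Otherwise we take $\fa=O_k$ and use Rankin's trick. By~\eqref{eq:HT}, these $\fb$ contribute at most
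$$\sum_{\Nm\fb<2B}2^{\omega(\fb)}\Big(\frac{\Nm\fb_R}{B^{1/20}}\Big)^{1/\log R}\ll\frac{B\log B}{(\log B)^5}.$$
This proves~\eqref{eq:hooley}.
\end{proof}

\section{Twisted sums over traces}\label{sec:twisted}

We now evaluate the contribution of one coset to the sum in Theorem~\ref{th:geodesics}. For $z\in\C$, put
$$F_s(z):=W\Big(\frac{|z|}X\Big)\Big(\frac{|z|}X\Big)^{2s-2}e(2c|z|).$$

\begin{lemma}\label{lem:bessel}
For $1\leq\sigma\leq2$, $X\geq1$ and $\xi\in\C$,
\begin{equation}\label{eq:Fbound}
\widehat F_s(\xi)\ll|s|^4X^{\frac32}\big(1+X\big||\xi|-c\big|\big)^{-3}.
\end{equation}
If $|\xi|=c$, then
$$\widehat F_1(\xi)=e(\tfrac18)\sqrt{2/c}\;X^{\frac32}\int_0^\infty W(u)u^{\frac12}\d u+O(X^{\frac12}).$$
\end{lemma}

\begin{proof}
The phase of the Fourier integral is $2c|z|-2\Re(z\xi)$. If $|\xi|\leq c/2$, its radial derivative is at least $c$, and four radial integrations by parts give $\widehat F_s(\xi)\ll|s|^4X^{-2}$. If $|\xi|\geq c/2$, we use
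$$\widehat F_s(\xi)=4\pi\int_0^\infty F_s(y)J_0(4\pi|\xi|y)y\d y.$$
For $x\gg1$ we can write $J_0(x)=e^{ix}J_+(x)+e^{-ix}J_-(x)$, where $J_\pm^{(j)}(x)\ll_jx^{-1/2-j}$ and $J_-(x)=e(\frac18)(2\pi x)^{-1/2}+O(x^{-3/2})$. The trivial bound and three integrations by parts give~\eqref{eq:Fbound}. When $|\xi|=c$ the term with $J_-$ does not oscillate, and it gives the asymptotic formula.
\end{proof}

For $\xi\in k$ define
\begin{equation}\label{eq:a}
a_n(\xi):=\widehat\Theta(\xi)\prod_{\p\mid\fb(\xi)}\frac{I_\p(\xi)}{(1-\Nm\p^{-2})|\xi|_\p},\qquad\fS_n(c):=\sum_{\xi\in k,\ |\xi|=c}a_n(\xi).
\end{equation}
The series converges absolutely, by Lemma~\ref{lem:theta} and Proposition~\ref{prop:annulus} with $\eta=0$. Its sum is real, since $a_n(-\xi)=\overline{a_n(\xi)}$.

\begin{proposition}\label{prop:twisted}
For fixed $c>0$ and $W\in C_c^\infty(0,\infty)$, as $X\to\infty$,
$$\sum_{\tau\in O_k}\alpha_n(\tau)W\Big(\frac{|\tau|}X\Big)e(2c|\tau|)=\Big(e(\tfrac18)C_n\sqrt{2/c}\;\fS_n(c)\int_0^\infty W(u)u^{\frac12}\d u+o(1)\Big)X^{\frac32}.$$
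\end{proposition}

\begin{proof}
By Proposition~\ref{prop:mass} and Lemmas~\ref{lem:admissible} and~\ref{lem:afe}, the left hand side is $C_n\sum_\fb E_\fb+O(X^\eps)$, where
$$E_\fb:=\frac1{2\pi i}\int_{(2)}H(s)Z_\fb(s)\frac{X^{2s-2}}{\Nm\fb^s}\sum_{\tau\in O_k}F_s(\tau)\Theta_s(\tau)r_\fb(\tau)\d s.$$
Suppose that $s=1$, or that $\sigma\in(1,2]$ is fixed. Poisson summation for $k\subset\A$ and Lemma~\ref{lem:local}(3) give
\begin{equation}\label{eq:poisson}
\sum_{\tau\in O_k}F_s(\tau)\Theta_s(\tau)r_\fb(\tau)=\sum_{\xi\in k,\ \fb(\xi)=\fb}\widehat F_s(\xi)\widehat\Theta_s(\xi)I(\xi).
\end{equation}
To bound the right hand side, we split $k_\Sigma$ into translates of $\mathcal B$. In each translate we use~\eqref{eq:Fbound}, and Proposition~\ref{prop:annulus} with $\eta=2^j/X$ for $j\geq0$. By Lemma~\ref{lem:theta}, this gives
\begin{equation}\label{eq:dyadic}
\sum_{B\leq\Nm\fb(\xi)<2B}\big|\widehat F_s(\xi)\widehat\Theta_s(\xi)I(\xi)\big|\ll_\sigma|s|^{O(1)}X^{\frac32}\Big(\frac{B^{3/2}}{X(\log2B)^{1/7}}+B^{\frac9{10}}\Big).
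\end{equation}
In particular the dual sum converges absolutely. As the function on $\A$ being summed is continuous and compactly supported, this justifies~\eqref{eq:poisson}.

\emph{Large ideals.} Let $B\geq X^{1/10}$. Moving the contour to a line $\sigma\in(1,2]$ and applying~\eqref{eq:dyadic}, we obtain
$$\sum_{B\leq\Nm\fb<2B}|E_\fb|\ll_\sigma X^{\frac32}\Big(\frac{X^2}B\Big)^{\sigma-1}\Big(\Big(\frac B{X^2}\Big)^{\frac12}(\log X)^{-\frac17}+B^{-\frac1{10}}\Big).$$
We take $\sigma=1+\frac1{400}$ if $B\leq X^2$, and $\sigma=2$ otherwise. Summing dyadically, we find that the ideals with $\Nm\fb\geq X^{1/10}$ contribute $O(X^{3/2}(\log X)^{-1/7})$.

\emph{Small ideals.} For $\Nm\fb<X^{1/10}$ we move the contour to $\sigma=\frac23$. On this line $X^{2s-2}\Theta_s(\tau)\ll Q(\tau)^{-1/6}$. By Lemma~\ref{lem:local}(3) and~\eqref{eq:conductors}, the shifted integrals contribute
$$\ll X^{\frac43+\eps}\sum_{\Nm\fb<X^{1/10}}2^{\omega(\fb)}\Nm\fb^{-\frac16}\ll X^{\frac{17}{12}+2\eps}.$$
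We have $Z_\fb(1)=\prod_{\p\mid\fb}(1-\Nm\p^{-2})^{-1}$. So by~\eqref{eq:poisson}, the residues at $s=1$ add up to
$$\sum_{\Nm\fb(\xi)<X^{1/10}}a_n(\xi)\widehat F_1(\xi).$$

Fix $B_1\geq1$. By~\eqref{eq:dyadic}, the terms with $\Nm\fb(\xi)\geq B_1$ contribute $O(X^{11/20}+X^{3/2}B_1^{-1/10})$. For the other terms, $X^{-3/2}\widehat F_1(\xi)\ll(1+||\xi|-c|)^{-3}$, and this majorant is summable against $|a_n(\xi)|$ by Lemma~\ref{lem:theta} and Proposition~\ref{prop:annulus}. By Lemma~\ref{lem:bessel}, $X^{-3/2}\widehat F_1(\xi)$ tends to $0$ off the circle $|\xi|=c$, and to $e(\frac18)\sqrt{2/c}\int W(u)u^{1/2}\d u$ on it. We let $X\to\infty$, using dominated convergence, and then let $B_1\to\infty$.
\end{proof}

\section{The singular series}

It remains to find a radius for which the main term does not vanish. The terms of $\fS_n(c)$ can have either sign, and there may be infinitely many of them. However, $a_n(\xi)$ is close to $1$ when $\xi$ is integral and small at the real places. We choose $c$ so that such terms dominate.

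\begin{lemma}\label{lem:singular}
There is a $c>0$ such that $\fS_n(c|n|^{-1/2})\geq0$ for all $n\in\mathcal N$, with strict inequality for $n=1$.
\end{lemma}

\begin{proof}
We will take $c=|\beta|^m$ with $\beta\in k^\times$ and $m$ a large integer. If no element of $k$ has modulus $|n|^{-1/2}$, then the sum $\fS_n(c|n|^{-1/2})$ is empty. For each of the other $n$, which include $n=1$, fix such an element $\xi_n$. Then
$$\fS_n(c|n|^{-\frac12})=\sum_{u\in U}a_n(\beta^m\xi_nu),\qquad U:=\{u\in k:|u|=1\}.$$
We show that this is positive for large $m$.

Let $\Sigma'$ be a finite set of real and finite places which contains the sets $\Sigma$ attached to all $n\in\mathcal N$. We take it so large that the $\xi_n$ are $\Sigma'$-units and
\begin{equation}\label{eq:tail}
\sum_{\fb\neq O_k,\ \fb\text{ prime to }\Sigma'}3^{\omega(\fb)}\Nm\fb^{-\frac32}\leq\frac12.
\end{equation}
Put $\Log\xi:=(\log|\xi|_v)_{v\in\Sigma'}$ and $\|\xi\|:=\max_{v\in\Sigma'}|\xi|_v$. Exactly one infinite place is missing from $\Sigma'$. So by Dirichlet's theorem, $\Log$ maps the $\Sigma'$-units onto a full lattice in $\R^{\Sigma'}$, with finite kernel. Let $\beta$ be a $\Sigma'$-unit with $\|\beta\|<1$.

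Write $a_n=a'a''$, where $a''$ collects the factors in~\eqref{eq:a} with $\p\notin\Sigma'$. The function $\Theta$ is a compactly supported probability density. Together with~\eqref{eq:weil} and~\eqref{eq:thetahat}, this gives
\begin{equation}\label{eq:aprime}
a'(\xi)=1_{\|\xi\|\leq1}+O\big(\min(\|\xi\|,\|\xi\|^{-1})\big),\qquad|a''(\xi)|\leq3^{\omega(\fb)}\Nm\fb^{-\frac32},
\end{equation}
where $\fb$ is the part prime to $\Sigma'$ of the denominator of $\xi$. Moreover $a''=1$ on $\Sigma'$-units. If $U=\{\pm1\}$, the sum over $U$ therefore tends to $2$, and we are done.

Otherwise $U$ contains a non-real element $u$. Since $k$ has only one complex place, its proper subfields are totally real, and so $k=\mathbb Q(u)$. As $\overline u=u^{-1}$, complex conjugation is an automorphism of $k$. We may assume that $\Sigma'$ was chosen stable under conjugation, and containing a place which it does not fix. Then
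$$E:=\{x\in\R^{\Sigma'}:x_{\overline v}=-x_v\text{ for all }v\}$$
has dimension $d\geq1$, and $\Log U\subset E$. Let $U'$ be the group of $\Sigma'$-units in $U$. It contains $\overline x/x$ for every $\Sigma'$-unit $x$, so $\Log U'$ is a full lattice in $E$.

The set $\Pi:=\{x\in E:x_v\leq-\log|\beta|_v\text{ for all }v\}$ is a compact convex neighbourhood of $0$ in $E$. For real $y$, the condition $\log\|\beta^m\xi_nu\|\leq y$ restricts $\Log u$ to a set lying between two dilates of $\Pi$ with factors $m+O(1+|y|)$; a dilate with negative factor is taken to be empty. Counting lattice points, we find that the number of such $u$ in a coset $\mathcal C$ of $U'$ is
$$Mm^d+O\big((1+|y|)(m+|y|)^{d-1}\big).$$
Here $M>0$ and the implied constant are independent of $\mathcal C$. By~\eqref{eq:aprime}, both
$$\sum_{u\in\mathcal C}a'(\beta^m\xi_nu)\qquad\text{and}\qquad\sum_{u\in\mathcal C}|a'(\beta^m\xi_nu)|$$
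are therefore equal to $Mm^d+O(m^{d-1})$, uniformly in $\mathcal C$.

The numerator ideal of $u\in U$ is the conjugate of its denominator ideal. Hence the coset of $u$ is determined by the part $\fb$ of its denominator prime to $\Sigma'$, and $\fb=O_k$ corresponds to $U'$. By~\eqref{eq:tail} and~\eqref{eq:aprime},
$$\sum_{u\in U}a_n(\beta^m\xi_nu)\geq\tfrac12Mm^d+O(m^{d-1}),$$
which is positive for large $m$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:geodesics}]
We apply~\eqref{eq:bytrace}. The function $y\mapsto W(y/X)e(2cy)$ has bounded derivative. So by~\eqref{eq:length} and Lemmas~\ref{lem:admissible} and~\ref{lem:afe}, we may replace $e^{\ell_n(\tau)/2}$ by $|n|^{-1/2}|\tau|$ with a total error $O(X^{1+\eps})$. We then use Proposition~\ref{prop:twisted} with $X|n|^{1/2}$ and $c|n|^{-1/2}$ in place of $X$ and $c$. This gives the asymptotic formula with
$$\fS_\Gamma(c):=\sqrt{2/c}\sum_{n\in\mathcal N}C_n|n|\,\fS_n(c|n|^{-\frac12}).$$
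For the value of $c$ in Lemma~\ref{lem:singular}, this is positive.
\end{proof}

\section{Applications to Weyl's law}

In this last section we return to the spectrum. Fix $c$ with $\fS_\Gamma(c)>0$, and a non-zero smooth $W\geq0$ supported in $[\frac54,\frac74]$. For large $T$, put $X:=T/(2\pi c)$ and
$$g(u):=W\Big(\frac{e^{u/2}}X\Big)e\big(2c\,e^{u/2}\big).$$
On the support of $g$ we have $u=2\log T+O(1)$. There the phase $4\pi ce^{u/2}$ has first derivative in $[\frac54T,\frac74T]$ and second derivative $\asymp T$. Repeated integration by parts gives
\begin{equation}\label{eq:negligible}
\widetilde g(t),\ \widetilde g\,'(t)\ll(T+|t|)^{-10}\qquad\big(t\in\R\smallsetminus[T,2T]\ \text{ or }\ t\in i[-1,1]\big).
\end{equation}
Van der Corput's second derivative test gives
\begin{equation}\label{eq:vdc}
\widetilde g\,'(t)\ll T^{-\frac12}\log T\qquad(t\in\R).
\end{equation}
We extend $S$ to an odd function and apply~\eqref{eq:trace} to $g(u)+g(-u)$. By Theorem~\ref{th:geodesics} and~\eqref{eq:negligible},
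\begin{equation}\label{eq:key}
\Big|\int_\R\widetilde g(t)\d S(t)\Big|\gg T^{\frac32}.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{th:weyl}]
We integrate by parts in~\eqref{eq:key}. Since $S(t)\ll1+|t|^3$, the bounds~\eqref{eq:negligible} and~\eqref{eq:vdc} give
$$T^{\frac32}\ll T^{-\frac12}\log T\int_T^{2T}|S(t)|\d t+1,$$
and~\eqref{eq:L1} follows.

Next we apply~\eqref{eq:trace} to the Gaussian with transform $e^{-t^2/T^2}$. The sum over geodesics is bounded as $T\to\infty$, so
$$\int_0^\infty\frac t{T^2}e^{-t^2/T^2}S(t)\d t\ll1.$$
Suppose that $\max(S(t),0)=o(t/\log t)$. Since $|S|=2\max(S,0)-S$, the same integral with $|S|$ in place of $S$ would be $o(T/\log T)$. This contradicts~\eqref{eq:L1}. The same argument applies to $-S$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:variance}]
Put $D(t):=S(t+\frac\Delta2)-S(t-\frac\Delta2)$ and
$$g_1(u):=g(u)\frac{\Delta u/2}{\sin(\Delta u/2)}.$$
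On the support of $g$ we have $0<\Delta u/2\leq2$, so the second factor and its derivatives are bounded. Hence $\widetilde g_1$ satisfies~\eqref{eq:negligible}, and $\|\widetilde g_1\|_2\ll1$ by Plancherel's theorem. The integral of $\widetilde g_1$ over $[t-\frac\Delta2,t+\frac\Delta2]$ equals $\Delta\widetilde g(t)$. By Fubini's theorem,
$$\Delta\int_\R\widetilde g(t)\d S(t)=\int_\R\widetilde g_1(t)D(t)\d t.$$
The bound on the total variation of $S$ gives $\int_t^{t+1}|D|\ll\Delta(1+|t|^3)$. So the range outside $[T,2T]$ contributes $O(\Delta)$. By~\eqref{eq:key} and the Cauchy--Schwarz inequality, $\Delta T^{3/2}\ll(TV(T,\Delta))^{1/2}$, as required.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:bianchi}]
Let $\zeta^*$ be the completed Dedekind zeta function of the Hilbert class field of $k$. By Efrat and Sarnak~\cite{ES85} (see also~\cite[Chapter 8]{EGM98}), $\varphi(s)$ equals $\zeta^*(s-1)/\zeta^*(s)$ up to a factor $\pm d^{s-1}$ with $d>0$. We use the functional equation, Stirling's formula, and the bound $O(\log t)$ for the argument of a Dedekind zeta function at $1+it$. They show that the integral in the definition of $N(t)$ is a linear combination of $t\log t$ and $t$, up to an error $O(\log t)$. The corollary now follows from Theorem~\ref{th:weyl}.
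\end{proof}

\end{document}
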